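# Controllability of the Navier–Stokes equation from an arbitrary set of positive measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the 2D incompressible Navier–Stokes equation in a smooth bounded domain, with the no-slip condition on the whole boundary. We prove that every finite energy state can be brought exactly to rest, at any prescribed time, by a bounded force supported in any prescribed measurable subset of space-time of positive measure. Positive measure is also necessary.

This implies the theorem of Coron, Marbach, Sueur and Zhang with no phantom force. For planar null controllability, it goes beyond the recent solutions of J.-L. Lions' problem, in which the control acts on an open set. The proof uses rough potential flows, a randomized stirring which carries fluid through the control set, and an iteration on shrinking annuli.

## 1. Introduction and statement of the main result

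### 1.1. Historical context

J.-L. Lions [18] asked whether a localized control can stop a viscous fluid in a given time, whatever its initial velocity. Coron, Marbach and Sueur [8] answered positively for Navier's slip condition. For the no-slip condition, Coron, Marbach, Sueur and Zhang [9], improving on [13], treated a rectangle controlled at both ends. They needed an additional "phantom" force in the whole rectangle, arbitrarily small in $L^1(0,T;H^k)$.

The problem was recently solved in smooth domains of dimension two and three by Huang, Liu and Zhuo [14] and by Liao, Lü, Wang and Zhang [17]; see also [15]. In these works the control acts on an open set during a time interval.

For linear equations, openness is known to be superfluous. The heat equation [2, 20] and the Stokes system [5] are null controllable from any space-time set of positive measure. We prove the same statement for the planar Navier–Stokes equation with large data.

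### 1.2. Statement of the main result

Let $\Omega\subset\mathbb R^2$ be bounded, open and connected, with $C^\infty$ boundary. Let $H$ and $V$ be the closures in $L^2$ and $H^1$ of the smooth divergence-free fields with compact support in $\Omega$. For $u_*\in H$ and $f\in L^2((0,T)\times\Omega)^2$, the system

$$
\partial_tu+(u\cdot\nabla)u-\Delta u+\nabla p=f,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_* \tag{1.1}
$$

has a unique Leray solution $u\in C([0,T];H)\cap L^2(0,T;V)$. We say that $f$ is *supported in* a measurable set if it vanishes almost everywhere outside that set.

**Theorem 1.** *Let $T>0$ and let $\mathcal E\subset(0,T)\times\Omega$ be any measurable set of positive measure. For every $u_*\in H$ there is a bounded force $f$ supported in $\mathcal E$ such that the solution of (1.1) satisfies $u(T)=0$.*

**Theorem 2.** *Assume in addition that $\mathcal E\cap\{t>T-\delta\}$ has positive measure for every $\delta>0$. Then, for every $u_*\in H$, the states $u(T)$ obtained with bounded forces supported in $\mathcal E$ are dense in $H$.*

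### 1.3. Comments and references

**Remark 1.1 (Optimality).** If $\mathcal E$ is negligible then $f=0$, and a nonzero solution never vanishes, by backward uniqueness [3]. Theorem 1 therefore characterizes the sets from which (1.1) is null controllable by integrable bounded forces. To our knowledge, it is new even for $\mathcal E=(0,T)\times E$ with $E$ measurable.

**Remark 1.2 (The rectangle).** Let $Q=(0,\ell)\times(-1,1)$, and let $u_*\in L^2(Q)^2$ be divergence free and tangent to the horizontal sides. Make $Q$ part of a longer straight section of a smooth annular channel $\Omega$.

The stream function of $u_*$ is constant on each horizontal side. By reflection and cutoff, it extends to a function of $H^1(\Omega)$ which is constant on each component of $\partial\Omega$. Thus $u_*$ extends to an element of $H$. Apply Theorem 1 with any $\mathcal E\subset(0,T)\times(\Omega\setminus\overline Q)$ of positive measure, and restrict the solution to $Q$. This gives the main theorem of [9] with zero phantom force. That consequence is already in [14, Corollary 23].

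**Remark 1.3 (Comparison with open control sets).** The set $\mathcal E$ may be closed with empty interior, and then it carries no nonzero continuous force. By zooming in on a density point, one can imitate a given smooth control, but only at a scale which depends on that control. This gives a bounded Reynolds number at each scale. A global result requires unbounded Reynolds numbers at one fixed scale.

**Remark 1.4 (Origin of the ideas).** Carrying the fluid through the control region and back is Coron's return method [7]. The use of oscillating potential flows, small at the wall, whose Stokes drift does the transport, appears in [14]. Oscillating flows are also central in [17]. Enlarging a space of available directions goes back to Agrachev and Sarychev [1]. Lemma 2.1 uses a commutator argument in the style of [6]. The local step follows Lebeau and Robbiano [16]; see [20] for measurable sets of times and [19] for nonlinear terms.

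**Remark 1.5 (What is not proved).** We do not treat dimension three, where vortex stretching defeats the estimates of Section 4. Nor do we treat boundary controls on a measurable set, or exact controllability to nonzero trajectories.

### 1.4. Strategy of the proof and plan of the paper

**Notation.** We identify $\mathbb R^2$ with $\mathbb C$, and set $x^\perp=(-x_2,x_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The norm of $L^2(\Omega)$ is $\|\cdot\|$, while $\|\cdot\|_p$ is the $L^p$ norm in *space-time*.

Let $P$ be the Leray projector and $A$ the Stokes operator. We write $\mathcal Sf$ for the solution of $\partial_tz+Az=Pf$ with zero initial value, and we put
$$\mathcal Qf:=\partial_t\mathcal Sf=Pf-A\mathcal Sf .$$
We use the following classical facts. Their constants are uniform for time intervals of bounded length.

- **(F1)** $\mathcal S$ maps $L^2(V')$ to $C(H)\cap L^2(V)$, and this space embeds in $L^4_{t,x}$.
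- **(F2)** $\mathcal Q$ and $\nabla^2\mathcal S$ are bounded on $L^p_{t,x}$ for $1<p<\infty$ (see [12]).
- **(F3)** $P$ maps $H^1(\Omega)^2$ continuously into $D(A^{1/8})$ (see [11]).
- **(F4)** Solutions of (1.1) depend continuously, in $C(H)\cap L^2(V)$, on $(u_*,f)\in H\times L^2(V')$. The Lipschitz constant depends only on the $L^4_{t,x}$ norm of one of the two solutions compared.

We write $(s,u_0)\rightsquigarrow(t,u_1)$ if $u_1$ is a limit in $H$ of states reached at time $t$, from $u_0$ at time $s$, with bounded forces supported in $\mathcal E$. This relation is closed in $u_1$, and it is transitive by (F4).

Let $\mathcal T\subset(0,T)$ be a nonempty measurable set all of whose points are density points. Consider a measurable set $\mathcal E'\subset\mathcal T\times\Omega$, with slices $E_t=\{x:(t,x)\in\mathcal E'\}$.

- $\mathcal E'$ is *admissible* if $(s,u(s))\rightsquigarrow(t,u(t))$ for every solution on $[s,t]$ whose force is bounded and supported in $\mathcal E'$. For instance, $\mathcal E\cap(\mathcal T\times\Omega)$ is admissible.
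- $\mathcal E'$ is *thick at* $(x_0,r)$ if $B(x_0,10\rho r)\subset\Omega$ and, for some half-plane $\Pi$ with $x_0\in\partial\Pi$,
$$\big|(\Pi\cap B(x_0,3r))\setminus E_t\big|\le10^{-4}r^2\qquad\text{for all }t\in\mathcal T.$$

Here $\rho$ is a large absolute constant, fixed in Section 3.

The first proposition is the main step. It adds an arbitrary field in an annulus, at the price of an uncontrolled but bounded perturbation $D$ in the inner disc.

**Proposition 1.6 (One stirring step).** *Let $\mathcal E'$ be admissible and thick at $(x_0,r)$, and let all balls be centered at $x_0$. Let $s\in\mathcal T$ and $\varepsilon>0$. Let $u_0\in H$ with $\operatorname{curl}u_0\in L^2_{\rm loc}(\Omega)$, and let $\varphi\in L^2(\Omega)^2$ be supported in $B_{2r}\setminus B_r$.*

*There exist $t\in\mathcal T\cap(s,s+\varepsilon)$, $D\in H^1_0(B_r)^2$ and $u_1\in H$ with $\operatorname{curl}u_1\in L^2_{\rm loc}(\Omega)$, such that $(s,u_0)\rightsquigarrow(t,u_1)$ and*
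$$
\begin{gathered}
\|u_1-u_0-P\varphi-PD\|\le\varepsilon,\qquad \|\nabla D\|\le C_0\|\operatorname{curl}u_0\|_{L^2(B_r)},\\
\|\operatorname{curl}u_1\|_{L^2(B_{r/2})}\le\|\operatorname{curl}u_0\|_{L^2(B_r)}+\varepsilon .
\end{gathered}
$$
*The constant $C_0$ is absolute.*

In the next two propositions, we assume that $\mathcal E\cap(\mathcal T\times\Omega)$ is thick at $(x_0,r)$ for some $x_0$ and all $r\le r_0$.

**Proposition 1.7 (Global approximate controllability).** *Let $s\in\mathcal T$, $u_0,u_1\in H$ and $\varepsilon>0$. There are $t\in\mathcal T\cap(s,s+\varepsilon)$ and a bounded force supported in $\mathcal E$ such that the solution with $u(s)=u_0$ satisfies $\|u(t)-u_1\|<\varepsilon$.*

**Proposition 1.8 (Local null controllability).** *Let $t_*\in\mathcal T$. There are times $t_0<t_*$, arbitrarily close to $t_*$, with the following property. Every state at time $t_0$ which is small enough in $H$ can be driven to zero at time $t_*$ by a bounded force supported in $\mathcal E$.*

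These propositions imply both theorems.

- For almost every $(t,x)\in\mathcal E$, the point $x$ is a density point of the slice of $\mathcal E$ at time $t$. By Fubini's theorem, some $x_0\in\Omega$ has this property for a set of times of positive measure.
- If $r_0$ is small enough, the inequality defining thickness holds for all $r\le r_0$ on a subset of these times of positive measure. Let $\mathcal T$ consist of the points of this subset which are density points of it.
- Take $s<t_*$ in $\mathcal T$, and $t_0\in(s,t_*)$ as in Proposition 1.8. Use no force until time $s$, then apply Proposition 1.7 with $u_1=0$ and $\varepsilon$ small. The energy decreases freely until $t_0$, and Proposition 1.8 brings the fluid to rest. This proves Theorem 1.
- For Theorem 2, start from $\mathcal E\cap\{t>T-\delta\}$. Proposition 1.7 brings the state close to the target at some time in $(T-\delta,T)$. If $\delta$ is small, the free evolution keeps it close until time $T$.

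Section 2 shows that rough potential flows of any size can be produced from $\mathcal E'$. Section 3 builds the stirring flow, and Section 4 proves Proposition 1.6. Propositions 1.7 and 1.8 are proved in Sections 5 and 6.

In Sections 2–4 we normalize $s=0$, $x_0=0$ and $r=1$. This uses the scaling $u\mapsto r\,u(s+r^2t,x_0+rx)$, which preserves the $L^2$ norm of the velocity.

## 2. Rough potential flows

### 2.1. Relaxed trajectories

Let $F$ and $g$ be bounded vector fields on a time interval $(0,T_1)$, supported in $\mathcal E'\cap\{|x|\le1\}$ and $\mathcal E'\cap\{|x|\le3\}$ respectively. The Cauchy transform
$$\mathcal CF(t,x)=\frac1{2\pi}\int\frac{F(t,\xi)}{x-\xi}\,d\xi$$
has real part $\Delta^{-1}\operatorname{div}F$ and imaginary part $\Delta^{-1}\operatorname{curl}F$. Hence $\nabla^\perp\operatorname{Im}\mathcal CF=F-\nabla\operatorname{Re}\mathcal CF$.

Fix $\chi\in C_c^\infty(B_{2\rho})$ equal to one on $B_\rho$, and set
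$$
\begin{aligned}
X&:=\nabla^\perp(\chi\operatorname{Im}\mathcal CF)=F-\nabla(\chi\operatorname{Re}\mathcal CF)+R,\\
R&:=(\operatorname{Im}\mathcal CF)\nabla^\perp\chi+(\operatorname{Re}\mathcal CF)\nabla\chi .
\end{aligned}\tag{2.1}
$$
The field $X$ is divergence free and compactly supported. It belongs to $L^\infty(L^4)$ by the Calderón–Zygmund theorem. The remainder $R$ is smooth in $x$. Neither has any regularity in time.

Put $z:=-\mathcal QR+\mathcal S\Delta R$, which is in $L^4_{t,x}$ by (F2). The function $\operatorname{curl}(z+R)$, extended by zero to $t<0$, solves the heat equation in $\Omega$. Therefore $\operatorname{curl}z$ is locally bounded in $\Omega$, uniformly in time.

The *relaxed trajectory* starting from $u_0\in H$ is
$$u=X+y,\qquad y=z+v,$$
where $v\in C(H)\cap L^2(V)$ solves
$$
\begin{gathered}
\partial_tv+Av+P\operatorname{div}(y\otimes y)=PG,\qquad v(0)=u_0,\\
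G:=g-(\operatorname{curl}y)X^\perp-(\operatorname{curl}R)u^\perp .
\end{gathered}\tag{2.2}
$$
This is the planar Navier–Stokes equation with a drift $z\in L^4_{t,x}$ and additional terms affine in $v$. Since
$$\Big|\int(\operatorname{curl}v)X^\perp\cdot v\Big|\le C\|X\|_{L^4}\|v\|^{1/2}\|\nabla v\|^{3/2},$$
the usual Galerkin argument gives a solution on all of $(0,T_1)$. Note that $\operatorname{curl}F$, which is only a distribution, does not appear in (2.2).

### 2.2. Relaxed trajectories are reachable

**Lemma 2.1.** *If $\mathcal E'$ is admissible, then $(0,u_0)\rightsquigarrow(t,u(t))$ for almost every $t\in(0,T_1)$.*

*Proof.* We use repeatedly that the weak derivatives of a Sobolev function vanish almost everywhere on its zero set.

*Step 1: there are bounded $f_n$ supported in $\mathcal E'$ such that $\mathcal Sf_n\to X+z$ in $L^4_{t,x}$.*

Let $h\in L^{4/3}_{t,x}$ annihilate all such fields $\mathcal Sf$. Let $\eta$ solve $-\partial_t\eta+A\eta=Ph$ with $\eta(T_1)=0$. Then $\eta=0$ almost everywhere on $\mathcal E'$. By (F2), $\partial_t\eta$ and $\nabla^2\eta$ belong to $L^{4/3}_{t,x}$, so they also vanish almost everywhere on $\mathcal E'$.

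The fields $X$ and $\eta$ are divergence free, so (2.1) gives
$$\iint h\cdot X=\iint(-\partial_t\eta-\Delta\eta)\cdot X=\iint(-\partial_t\eta-\Delta\eta)\cdot R .$$
On the other hand, $\iint h\cdot z=\iint(\partial_t\eta+\Delta\eta)\cdot R$ by duality. Thus $h$ annihilates $X+z$, and the Hahn–Banach theorem applies.

*Step 2: the following element of $L^2(V')$ is a limit of fields $Pf_n'$, with $f'_n$ bounded and supported in $\mathcal E'$:*
$$\mathcal N:=P\big[\operatorname{div}(u\otimes u-y\otimes y)-(\operatorname{curl}y)X^\perp-(\operatorname{curl}R)u^\perp\big].$$

By Hahn–Banach again, it suffices to show, for almost every $t$, that $\mathcal N(t)$ annihilates each $\eta\in V$ which vanishes almost everywhere on $E_t$.

Let a subscript $\delta$ denote convolution in $x$ with a mollifier $\varrho_\delta$. Up to the gradient of a compactly supported function,
$$\operatorname{div}(u_\delta\otimes u_\delta-y_\delta\otimes y_\delta)=(\operatorname{curl}y_\delta)X_\delta^\perp+(\operatorname{curl}R_\delta)u_\delta^\perp+(\operatorname{curl}F_\delta)u_\delta^\perp .$$
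We must show that the last term, tested against $\eta$, tends to zero. After an integration by parts, it is bounded by a constant times
$$\int|F_\delta||u_\delta||\nabla\eta|+\int|F_\delta||\eta||\nabla u_\delta| .$$
The first integral tends to $\int|F||u||\nabla\eta|=0$. For the second, the identity $|F||\eta|=0$ gives
$$|F_\delta(x)||\eta(x)|\le\int\varrho_\delta(\xi)\,|F(x-\xi)|\,|\eta(x)-\eta(x-\xi)|\,d\xi .$$
The right-hand side is $O(\delta)$ in $L^2$, and $\delta\nabla u_\delta\to0$ in $L^2_{\rm loc}$. This proves the claim.

*Step 3.* The field $\tilde u_n=\mathcal Sf_n+v$ starts from $u_0$ and tends to $u$ in $L^4_{t,x}$. It solves (1.1) with force
$$f_n+g+\mathcal N+\operatorname{div}(\tilde u_n\otimes\tilde u_n-u\otimes u).$$
This differs from $f_n+g+f_n'$ by $o(1)$ in $L^2(V')$. By (F4), the solutions with force $f_n+g+f_n'$ tend to $u$ in $L^4_{t,x}$. A subsequence converges in $H$ at almost every time, and admissibility concludes the proof. ∎

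### 2.3. The vorticity equation

Assume that $w_0:=\operatorname{curl}u_0\in L^2_{\rm loc}(\Omega)$, and set $w:=\operatorname{curl}(y+R)$. Taking the curl of (2.2) gives
$$\partial_tw-\Delta w=\operatorname{curl}G-\operatorname{curl}\operatorname{div}(y\otimes y),\qquad w(0)=w_0 . \tag{2.3}$$
Since $\operatorname{curl}(w u^\perp)=\operatorname{div}(wu)$, this is equivalent to
$$\partial_tw+\operatorname{div}(wu)-\Delta w=\operatorname{curl}g. \tag{2.4}$$

We have $w\in C(L^2_{\rm loc})\cap L^2(H^1_{\rm loc})$, which justifies the energy estimates below. Indeed, after multiplication by a cutoff, $w\in L^2_{t,x}$ solves an equation of the form (2.4) in $\mathbb R^2$. Its drift is divergence free and in $L^4_{t,x}$, and its source is in $L^2(H^{-1})+L^{4/3}_{t,x}$. Such an equation has a solution in the energy class. It has at most one in $L^2_{t,x}$, because $(\partial_t-\Delta)^{-1}\operatorname{div}$ maps $L^{4/3}_{t,x}$ to $L^2_{t,x}$ and $\|u\|_4$ is small on short time intervals.

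## 3. Construction of the stirring flow

By density, it suffices to prove Proposition 1.6 for $\varphi\in C_c^\infty(\{1<|x|<2\})^2$. Let $k\to\infty$ be an integer, and set
$$L=2^k,\qquad \tau=L^{-K},\qquad N=\tau^{-4},\qquad T_1=2\tau,\qquad\rho=2^{11K}+2 .$$

We write $a\preceq b$ when $a\le C'L^Cb$, where $C'$ is independent of $k$ and the exponent $C$ is *absolute*. In particular, $C$ does not depend on $K$. Finitely many such exponents occur. We fix the integer $K$ so large that $\tau^{1/8}L^C\to0$ for all of them. Thus $\rho$ is absolute.

### 3.1. A twist generated by an oscillating multipole

Let $h_0(x)=\chi_0(|x|)\,x^{-k}$, where $\chi_0$ is smooth, vanishes on $[0,1/10]$ and equals one on $[1/5,\infty)$. Put $Y_1=\nabla^\perp\operatorname{Re}h_0$ and $Y_2=\nabla^\perp\operatorname{Im}h_0$. Then
$$Y:=\tfrac12(Y_1\cdot\nabla Y_2-Y_2\cdot\nabla Y_1)=\tfrac12\nabla^\perp\det Dh_0 .$$
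The Jacobian $\det Dh_0$ is radial, and it equals $k^2|x|^{-2k-2}$ for $|x|\ge1/5$. So the flow $\Psi_\sigma$ of $Y$ rotates each circle centered at the origin. For $|x|\ge1/5$, its angular velocity is
$$-k^2(k+1)|x|^{-2k-4}. \tag{3.1}$$

Let $S=L^3$. For $\mu>0$, let $\Xi_\sigma$, $0\le\sigma\le S$, be the area-preserving flow of
$$\mu^{-1}W(\sigma/\mu^2,x),\qquad W(\theta,x)=Y_1(x)\cos\theta+Y_2(x)\sin\theta .$$

**Lemma 3.1.** *There is an absolute $C_1$ such that, for $\mu=L^{-C_1}$ and $k$ large, $|\Xi_\sigma-\Psi_\sigma|\le1/L$ on $[0,S]\times\mathbb R^2$. Moreover, the derivatives in $x$ of $\Xi_\sigma^{\pm1}$ of orders one to three are $\preceq1$.*

*Proof.* The derivatives of any fixed positive order of $Y_1$, $Y_2$ and $\Psi_\sigma^{\pm1}$ are $\preceq1$, and so are $Y_1$ and $Y_2$ themselves. Let $\xi_1=Y_1\sin\theta-Y_2\cos\theta$, so that $\partial_\theta\xi_1=W$. The mean in $\theta$ of $\xi_1\cdot\nabla W$ is $Y$. Let $\xi_2$ be a periodic primitive of $\xi_1\cdot\nabla W-Y$.

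For $\mu$ small, make the change of variables
$$x=x'+\mu\xi_1(\sigma/\mu^2,x')+\mu^2\xi_2(\sigma/\mu^2,x').$$
The equation of the flow becomes $\dot x'=Y(x')+\mu e$, where $\|e\|_{C^3_x}\preceq1$ uniformly in $\mu$. Writing $x'=\Psi_\sigma(x'')$ gives $\dot x''=\mu\tilde e$, with $\|\tilde e\|_{C^3_x}\preceq1$.

If $C_1$ is large enough, the flow in the variable $x''$ and the first change of variables both differ from the identity by $\preceq\mu$ in $C^3$. The estimates follow by composition. ∎

### 3.2. Probability of hitting the control set

For $|c|\le1/50$, put $\Phi^{c,\sigma}(x)=c+\Xi_\sigma(x-c)$. For $k$ large,
$$\big||\Phi^{c,\sigma}(x)|-|x|\big|\le1/20 . \tag{3.2}$$
Draw $(c,\sigma)$ uniformly from $B_{1/50}\times[0,S]$. Let $m_t(x)$ be the probability that $\Phi^{c,\sigma}(x)\in E_t$.

**Lemma 3.2.** *We have $1/m_t(x)\preceq1$, uniformly for $t\in\mathcal T$ and $1\le|x|\le2$.*

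*Proof.* Choose coordinates in which $x=(|x|,0)$. Let $\Sigma$ be the set of points $x'$ which make an angle at least $\pi/4$ with $x$ and satisfy $\big||x'|-|x|\big|\le1/2000$. Any half-plane bounded by a line through the origin meets $\Sigma$ in measure at least $10^{-3}$. By thickness, $|\Sigma\cap E_t|\ge9\cdot10^{-4}$.

Fix $|c_2|\le10^{-3}$. We claim that the image of the rectangle $|c_1|\le10^{-2}$, $0\le\sigma\le S$ under $(c_1,\sigma)\mapsto\Phi^{c,\sigma}(x)$ contains $\Sigma$. Let $x'\in\Sigma$. Up to an error of at most $|c|^2$,
$$|x-c|-|x'-c|=|x|-|x'|+c\cdot\Big(\frac{x'}{|x'|}-\frac x{|x|}\Big).$$
For $c_1=\pm10^{-2}$, the left-hand side therefore has sign $\mp$ and modulus at least $10^{-3}$. By Lemma 3.1, $|\Xi_\sigma(x-c)|-|x'-c|$ has opposite signs on these two sides of the rectangle.

Now choose continuous arguments. Take that of $x'-c$ in $(-2\pi+\pi/8,-\pi/8)$, and that of $\Xi_\sigma(x-c)$ in $(-\pi/8,\pi/8)$ at $\sigma=0$. By (3.1) and Lemma 3.1, the latter is below $-2\pi$ at $\sigma=S$. The difference of the two arguments thus has opposite signs on the other two sides. The Poincaré–Miranda theorem proves the claim.

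The map just considered has Lipschitz constant $\preceq1$. By the area formula,
$$|\Sigma\cap E_t|\preceq\big|\{(c_1,\sigma):\Phi^{c,\sigma}(x)\in E_t\}\big| .$$
Integrate in $c_2$ and divide by $|B_{1/50}|\,S$. ∎

### 3.3. The time schedule and the force $g$

Cut $(0,\tau)$ into $N$ equal intervals $I$. Call $I$ *active* if $|I\cap\mathcal T|\ge|I|/2$. Since $0$ is a density point of $\mathcal T$, the number $N'$ of active intervals is at least $N/2$ for $k$ large.

Cut each active $I$ into $3N$ consecutive subintervals containing equal measures of $\mathcal T$, and group them into $N$ consecutive triples. To each triple attach an independent draw $(c,\sigma)$. During the triple, set $\Phi_t=\Phi^{c,\sigma(t)}$, where:

- on the first subinterval, $\sigma(t)$ goes from $0$ to $\sigma$, with constant speed on $\mathcal T$ and zero speed off $\mathcal T$;
- on the second subinterval, called a *pause*, $\sigma(t)=\sigma$;
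- on the third subinterval, $\sigma(t)$ returns to $0$ in the same way.

At all other times of $(0,2\tau)$, set $\Phi_t=\mathrm{id}$. Then $\Phi_t$ is the flow of a field
$$U(t,x)=\nabla^\perp\operatorname{Im}\big(a(t)\,h_0(x-c(t))\big),\qquad |a|\preceq N^2/\tau=\tau^{-9}, \tag{3.3}$$
where $a$ is complex valued and vanishes outside $\mathcal T\cap(0,\tau)$.

If $t\in\mathcal T$ lies in a pause of $I$ and $1\le|x|\le2$, define
$$\gamma(t,x)=\frac3{N'|I\cap\mathcal T|}\,\frac{\mathbf 1_{E_t}(\Phi_t(x))}{m_t(x)} .$$
Set $\gamma=0$ otherwise. By Lemma 3.2, $|\gamma|\preceq\tau^{-1}$.

For each $x$, the quantity $N'\int_I\gamma\,dt$ is the average of $N$ independent random variables, each of mean one and of size $\preceq1$. Its variance is $\preceq1/N$. Integrating in $x$, we can fix the draws so that, for every active $I$,
$$\Big\|N'\int_I\gamma\,dt-1\Big\|_{L^2(B_2\setminus B_1)}\preceq N^{-1/2}. \tag{3.4}$$

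We define $g$ by
$$D\Phi_t(x)^{T}\,g(t,\Phi_t(x))=\gamma(t,x)\,\varphi(x). \tag{3.5}$$
It is bounded and supported in $\mathcal E'\cap\{|x|\le3\}$.

### 3.4. Realization of the multipole

**Lemma 3.3.** *Let $|c|\le1/50$ and $\delta>0$. There is a bounded measurable $F_c$, supported in $\mathcal E'\cap\{|x|\le1/10\}$, such that*
$$|\mathcal CF_c(t,x)-(x-c)^{-k}|\le\delta\qquad\text{for }t\in\mathcal T,\ |x|\ge1/5 .$$

*Proof.* Let $\mathcal H$ be the set of measurable $b:B_{1/10}\to[0,1]$ with $\int b\ge1/100$. It is weak-$*$ compact. By thickness, it contains the restriction of $\mathbf 1_{E_t}$ for every $t\in\mathcal T$.

Fix $b\in\mathcal H$. Suppose that a measure $\nu$ on the circle $|x|=1/5$ annihilates $\mathcal C(bp)$ for every continuous $p$. The holomorphic function $\xi\mapsto\int(x-\xi)^{-1}d\nu(x)$ then vanishes on a set of positive measure, hence on $B_{1/5}$. Differentiating at $c$ shows that $\nu$ annihilates $(x-c)^{-k}$. So there is a continuous $p$ such that $|\mathcal C(bp)-(x-c)^{-k}|<\delta$ on the circle.

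The same $p$ works in a weak-$*$ neighborhood of $b$. Therefore a finite list of functions $p$ suffices for all of $\mathcal H$. Let $F_c(t)=\mathbf 1_{E_t\cap B_{1/10}}\,p$, with the first suitable $p$ in the list. The maximum principle extends the bound to $|x|\ge1/5$. ∎

We take $\delta=\tau^{11}$ and $F(t)=a(t)F_{c(t)}(t)$. Our choice of $\rho$ gives $|x-c|^{-k}\le\tau^{11}$ for $|x|\ge\rho-1$. By (2.1), (3.3) and Cauchy's estimates,
$$\sup_t\|R(t)\|_{C^2}=O(\tau),\qquad\sup_t\ \sup_{|x|\ge1/4}|X-U|=O(\tau). \tag{3.6}$$
We have no useful bound on $X$ in $B_{1/4}$, and we shall not need one.

## 4. Estimates on the relaxed trajectory

Let $u$ be the relaxed trajectory on $(0,2\tau)$ associated with these fields $F$ and $g$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to the limit $k\to\infty$.

### 4.1. The injected vorticity

Let $M=D\Phi_t^{-1}D\Phi_t^{-T}$. By Lemma 3.1, $M$, $M^{-1}$ and $\nabla M$ are $\preceq1$. Let $Z$ solve
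$$\partial_tZ-\operatorname{div}(M\nabla Z)=\operatorname{curl}(\gamma\varphi)\quad\text{in }(0,2\tau)\times\mathbb R^2,\qquad Z(0)=0 .$$
By (3.5), this is the transport-diffusion equation with drift $U$ and source $\operatorname{curl}g$, written in Lagrangian coordinates.

**Lemma 4.1.** *We have*
$$\|Z\|_2\preceq\tau^{1/2},\qquad\|Z\|_4\preceq\tau^{1/4},\qquad\|Z-\operatorname{curl}\varphi\|_{L^2((\tau,2\tau)\times\mathbb R^2)}\preceq\tau^{3/2}.$$

*Proof.* Let $\bar\gamma(t)=N/(N'\tau)$ on the active intervals, and $\bar\gamma=0$ elsewhere. Put
$$Z_0(t)=\Big(\int_0^t\bar\gamma\Big)\operatorname{curl}\varphi,\qquad\Gamma=(\gamma-\bar\gamma)\varphi .$$
Then $Z_0=\operatorname{curl}\varphi$ for $t\ge\tau$. Write $Z=Z_0+Z_1+Z_2$, where $Z_1$ and $Z_2$ solve the same equation as $Z$, with sources $\operatorname{div}(M\nabla Z_0)$ and $\operatorname{curl}\Gamma$ respectively. The evolution is a contraction in $L^p$, so $\|Z_1(t)\|_{L^p}\preceq\tau$ for $p=2,4$.

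Multiplying the equation for $Z_2$ by $Z_2^5$ gives
$$\frac d{dt}\|Z_2\|_{L^6}^2\preceq\|\Gamma\|_{L^6}^2\preceq\tau^{-2}.$$
Hence $\|Z_2\|_6\preceq\tau^{-1/3}$.

We estimate $\|Z_2\|_2$ by duality. Let $\|h\|_2=1$, and solve $-\partial_t\theta-\operatorname{div}(M\nabla\theta)=h$ with $\theta(2\tau)=0$. Multiply by $-\Delta\theta$ and use Grönwall's lemma, recalling that $\tau L^C\to0$. This gives
$$\sup_t\|\nabla\theta\|_{L^2}+\|\nabla^2\theta\|_2+\|\partial_t\theta\|_2\preceq1 .$$
On each of the $N$ intervals $I$, let $\bar\theta$ be the time average of $\theta$. On $(0,\tau)$ we have $\|\theta-\bar\theta\|_2\preceq\tau/N$ and $\|\nabla^2(\theta-\bar\theta)\|_2\preceq1$. By interpolation, $\|\nabla(\theta-\bar\theta)\|_2\preceq(\tau/N)^{1/2}$.

Moreover, $\|\Gamma\|_2\preceq\tau^{-1/2}$, and $\|\int_I\Gamma\,dt\|_{L^2}\preceq N^{-3/2}$ by (3.4). Splitting $\theta=(\theta-\bar\theta)+\bar\theta$, we obtain
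$$\Big|\iint Z_2h\Big|=\Big|\iint\Gamma\cdot\nabla^\perp\theta\Big|\preceq\tau^{-1/2}(\tau/N)^{1/2}+N\cdot N^{-3/2}\preceq\tau^2 .$$
Thus $\|Z_2\|_2\preceq\tau^2$, and $\|Z_2\|_4\le\|Z_2\|_2^{1/4}\|Z_2\|_6^{3/4}\preceq\tau^{1/4}$. The three estimates follow. ∎

Take $\vartheta\in C_c^\infty(\{3/4<|x|<3\})$ equal to one for $1\le|x|\le2$, and set
$$\zeta=(\vartheta Z)\circ\Phi_t^{-1},\qquad\omega=w-\zeta .$$
By (3.2), $\zeta$ is supported in $\{1/2<|x|<4\}$. It solves
$$\partial_t\zeta+\operatorname{div}(\zeta U)-\Delta\zeta=\operatorname{curl}g+e_0 .$$
Here $e_0$ comes from the commutator of $\vartheta$ with $\operatorname{div}(M\nabla\,\cdot\,)$, so $\|e_0\|_{L^2(H^{-1})}\preceq\|Z\|_2\preceq\tau^{1/2}$. Subtracting from (2.4), we get
$$
\begin{gathered}
\partial_t\omega+\operatorname{div}(\omega u)-\Delta\omega=e,\qquad\omega(0)=w_0,\\
e:=-e_0-\operatorname{div}\big(\zeta(u-U)\big).
\end{gathered}\tag{4.1}
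$$

### 4.2. The a priori bound

**Lemma 4.2.** *We have $\|y\|_4=o(1)$ and $\|e\|_{L^2(H^{-1})}\preceq\tau^{1/4}$. Moreover, $\omega$ is bounded in $L^\infty(L^2(B_{4\rho}))\cap L^4((0,2\tau)\times B_{4\rho})$, uniformly in $k$.*

*Proof.* We work on any interval $(0,t')\subset(0,2\tau)$ on which $\|y\|_4\le1$. There, (3.6) shows that $u-U$ is bounded in $L^4_{t,x}$ on $\Omega\setminus B_{1/4}$. Lemma 4.1 then gives the bound on $e$.

*Step 1: the outer zone.* Outside $B_{2\rho}$ we have $G=0$, $u=y$ and $\omega=w=\operatorname{curl}y$. Let $\chi_2\in C_c^\infty(\{3\rho<|x|<6\rho\})$ equal one for $4\rho\le|x|\le5\rho$. By (2.3),
$$\|(\partial_t-\Delta)(\chi_2w)\|_{L^2(H^{-2})}\le C(\|y\|_2+\|y\|_4^2).$$
The energy estimate for the heat equation in $H^{-1}$ yields $\|\chi_2w\|_2=O(1)$.

*Step 2: the enstrophy.* Let $\chi_3\in C_c^\infty(B_{5\rho})$ equal one on $B_{4\rho}$. Then $\chi_3\omega$ solves (4.1) with the additional source
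$$\omega\,y\cdot\nabla\chi_3-2\operatorname{div}(\omega\nabla\chi_3)+\omega\Delta\chi_3 .$$
By Step 1, this source is $O(1)$ in $L^{4/3}_{t,x}+L^2(H^{-1})$. The drift $u$ is divergence free, so it disappears from the energy estimate, *whatever its size*. Hence $\chi_3\omega$ is bounded in $L^\infty(L^2)\cap L^2(H^1)$, and therefore in $L^4_{t,x}$. Adding $\zeta$, we find
$$\|w\|_{L^4(L^2(B_{4\rho}))}\preceq\tau^{1/4}. \tag{4.2}$$

*Step 3: the velocity.* The force $G$ may be huge, but its primitive in time is small modulo gradients.

Let $\mathcal B$ be the regularized Bogovskii operator of the disc $B_{4\rho}$, rotated by a right angle [10]. It preserves compactness of supports in $B_{4\rho}$. It is bounded from $H^j$ to $H^{j+1}$ for every integer $j$, and $\operatorname{curl}\mathcal Bb=b$ when $b$ has mean zero. In particular, $P\mathcal B\operatorname{curl}G'=PG'$ for every field $G'$ with compact support in $B_{4\rho}$.

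Let $\chi_1\in C_c^\infty(B_{3\rho})$ equal one on $B_{2\rho}$. Since $G$ is supported in $B_{2\rho}$, equation (2.3) gives
$$\operatorname{curl}G=\partial_t(\chi_1w)-J,\qquad J:=\chi_1\big(\Delta w-\operatorname{curl}\operatorname{div}(y\otimes y)\big).$$
Put $\Theta:=\mathcal B(\chi_1(w-w_0))$. Then $PG=P\partial_t\Theta-P\mathcal BJ$, and (2.2) becomes
$$y=e^{-tA}u_0+z+\mathcal Q\Theta-\mathcal S\big(\mathcal BJ+\operatorname{div}(y\otimes y)\big). \tag{4.3}$$
By (4.2),
$$\|\Theta\|_{L^4(H^1)}\preceq\tau^{1/4},\qquad\|\mathcal BJ\|_{L^2(H^{-1})}\le o(1)+C\|y\|_4^2. \tag{4.4}$$
We also have $\|e^{-tA}u_0\|_4=o(1)$, because the time interval shrinks, and $\|z\|_4=O(\tau)$, by (3.6). Therefore (F1) and (F2) give
$$\|y\|_4\le o(1)+C\|y\|_4^2,$$
uniformly in $t'$. The left-hand side is continuous in $t'$ and vanishes at $t'=0$. For $k$ large, it follows that $\|y\|_4=o(1)$ on the whole interval $(0,2\tau)$. ∎

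### 4.3. The final state. Proof of Proposition 1.6

**Choice of the final time.** By (F3), the smoothing estimate for $e^{-tA}$ and (4.4),
$$\|A\mathcal S\Theta\|_2\le C\tau^{1/8}\|\Theta\|_{L^2(H^1)}\preceq\tau^{5/8}.$$
Thus $A\mathcal S\Theta$, $z$ and $Z-\operatorname{curl}\varphi$ are all $o(\tau^{1/2})$ in $L^2(\tau,2\tau;L^2)$.

The set $\mathcal T$ fills at least half of $(\tau,2\tau)$. So we can choose $t_k\in\mathcal T\cap(\tau,2\tau)$ at which these three quantities tend to zero in $L^2$, and at which Lemma 2.1 applies. At this time $X=R=0$ and $\Phi_{t_k}=\mathrm{id}$. Using (4.3), (4.4) and (F1), we get
$$u(t_k)=u_0+P\Theta(t_k)+o(1)\ \text{ in }H,\qquad\zeta(t_k)\to\operatorname{curl}\varphi\ \text{ in }L^2. \tag{4.5}$$

**The vorticity returns to its place outside the core.** Let $\theta\in C_c^\infty(B_{3\rho})$ be constant on $B_{1/3}$, and put $\theta_t=\theta\circ\Phi_t^{-1}$. By (3.2), $\theta_t$ is constant on $B_{1/4}$ and supported in $B_{4\rho}$. Its spatial derivatives of order at most two are $\preceq1$, and
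$$(\partial_t+u\cdot\nabla)\theta_t=(u-U)\cdot\nabla\theta_t .$$
Testing (4.1) against $\theta_t$ and against $\theta_t^2\omega$ gives
$$
\begin{aligned}
\frac d{dt}\int\omega\theta_t&=\int\omega\big(\Delta\theta_t+(u-U)\cdot\nabla\theta_t\big)+\langle e,\theta_t\rangle,\\
\frac12\frac d{dt}\int\omega^2\theta_t^2&\le\int\omega^2\big(|\nabla\theta_t|^2+\theta_t\,(u-U)\cdot\nabla\theta_t\big)+\langle e,\theta_t^2\omega\rangle .
\end{aligned}
$$
Only the values of $u-U$ outside $B_{1/4}$ appear. By Hölder's inequality, Lemma 4.2 and the $L^2(H^1)$ bound from its proof, the time integrals of both right-hand sides are $\preceq\tau^{1/4}$. Hence
$$\int\omega(t_k)\,\theta\to\int w_0\,\theta,\qquad\|\theta\,\omega(t_k)\|\le\|\theta w_0\|+o(1). \tag{4.6}$$

**Conclusion.** Take $0\le\theta\le1$, supported in $B_1$ and equal to one on $B_{1/2}$. Since $\operatorname{curl}u(t_k)=\omega(t_k)$ in $B_{1/2}$, we obtain
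$$\|\operatorname{curl}u(t_k)\|_{L^2(B_{1/2})}\le\|w_0\|_{L^2(B_1)}+o(1). \tag{4.7}$$

Along a subsequence, $\chi_1(\omega(t_k)-w_0)$ converges weakly in $L^2$ to some $d$. By (4.6), $d$ annihilates every smooth function which is constant on $B_{1/3}$. So $d$ is supported in $\overline{B_{1/3}}$ and has mean zero. By (4.7), $\|d\|\le2\|w_0\|_{L^2(B_1)}$.

Bogovskii's theorem provides $D\in H^1_0(B_1)^2$ with $\operatorname{curl}D=d$ and $\|\nabla D\|\le C_0\|w_0\|_{L^2(B_1)}$. The operator $\mathcal B$ is compact on $L^2$, so
$$P\Theta(t_k)\to P\mathcal B\operatorname{curl}(\varphi+D)=P\varphi+PD .$$
By (4.5), (4.7) and Lemma 2.1, the proposition holds with $t=t_k$ and $u_1=u(t_k)$, for $k$ large in the subsequence. ∎

## 5. From annuli to the whole domain

We prove Proposition 1.7. Let $\mathcal K$ be the set of $\phi\in H$ with the following property. For all $s\in\mathcal T$, $u_0\in H$, $\lambda\in\mathbb R$ and $\varepsilon>0$, there are $t\in\mathcal T\cap(s,s+\varepsilon)$ and $u_1\in H$ such that
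$$(s,u_0)\rightsquigarrow(t,u_1),\qquad\|u_1-u_0-\lambda\phi\|<\varepsilon .$$
By transitivity, $\mathcal K$ is a closed subspace of $H$. We must show that $\mathcal K=H$.

### 5.1. Filling a disc

**Lemma 5.1.** *Let $\mathcal E'$ be admissible and thick at $(x_0,r)$ for all $r\le r_0$. Then $PL^2(B(x_0,2r_0))^2\subset\mathcal K$.*

*Proof.* Let $D_0\in L^2(B_{2r_0})^2$. Let the initial state evolve freely until a nearby time of $\mathcal T$ at which it belongs to $V$. We may thus assume that $u_0\in V$. Put $r_n=2^{-n}r_0$ and $e_*=\|\operatorname{curl}u_0\|+1$. Choose $\varepsilon_n>0$ with an arbitrarily small sum, at most one.

Suppose that we have reached a state $u_n$, and that $D_n$ is supported in $B_{2r_n}$. Apply Proposition 1.6 to $u_n$, at scale $r_n$, with tolerance $\varepsilon_n$ and $\varphi=\mathbf 1_{B_{2r_n}\setminus B_{r_n}}D_n$. This produces a state $u_{n+1}$ and a field $D^{(n)}\in H^1_0(B_{r_n})^2$. Set
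$$D_{n+1}=\mathbf 1_{B_{r_n}}D_n-D^{(n)} .$$
Then
$$\|(u_{n+1}+PD_{n+1})-(u_n+PD_n)\|\le\varepsilon_n .$$

By induction, $\|\operatorname{curl}u_n\|_{L^2(B_{r_n})}\le e_*$. Hence $\|\nabla D^{(n)}\|\le C_0e_*$, and $\|D^{(n)}\|_{L^4}\le Cr_n^{1/2}e_*$ by the Sobolev inequality. Since $D_{n+1}=\mathbf 1_{B_{r_n}}\big(D_0-\sum_{j\le n}D^{(j)}\big)$, we get
$$\|D_{n+1}\|\le\|D_0\|_{L^2(B_{r_n})}+Ce_*\,r_n^{1/2}\sum_{j\le n}r_j^{1/2}\longrightarrow0 .$$
After finitely many steps, of total duration at most $\sum\varepsilon_n$, the state is as close to $u_0+PD_0$ as we wish. ∎

### 5.2. New admissible sets

**Lemma 5.2.** *If $O\subset\Omega$ is open and $PL^2(O)^2\subset\mathcal K$, then $\mathcal T\times O$ is admissible.*

*Proof.* By density, (F4) and transitivity, it suffices to consider a force $f=\mathbf 1_{\mathcal T}(t)f_1(x)$ on an interval $(s,t)$, with $f_1\in L^2(O)^2$.

Cut $(s,t)$ into $n$ equal open intervals $I_i$. Whenever $|I_i\cap\mathcal T|>0$, pick $s_i\in I_i\cap\mathcal T$. Let $u_n$ start from $u(s)$, evolve freely between the times $s_i$, and jump by $|I_i\cap\mathcal T|\,Pf_1$ at each $s_i$. By the definition of $\mathcal K$ and the continuity of the free flow, $(s,u(s))\rightsquigarrow(t,u_n(t))$.

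Let $z_n$ be the solution of the Stokes system with zero initial value and the same jumps. By the strong continuity of $e^{-tA}$, $z_n\to\mathcal Sf$ in $H$, uniformly in time. The sequence $z_n$ is bounded in $L^2(V)$, so it also converges in $L^4_{t,x}$.

The field $v_n=u_n-z_n$ has no jumps, and it solves
$$\partial_tv_n+Av_n+P\operatorname{div}\big((v_n+z_n)\otimes(v_n+z_n)\big)=0 .$$
The field $u-\mathcal Sf$ solves the same equation with $\mathcal Sf$ in place of $z_n$. The energy estimate for the difference gives $v_n\to u-\mathcal Sf$ in $C(H)$. Thus $u_n(t)\to u(t)$. ∎

### 5.3. Proof of Proposition 1.7

Let $O$ be the union of all open sets $O'\subset\Omega$ such that $PL^2(O')^2\subset\mathcal K$. Since $\mathcal K$ is a closed subspace, $PL^2(O)^2\subset\mathcal K$. Lemma 5.1, applied to $\mathcal E\cap(\mathcal T\times\Omega)$, shows that $O$ is not empty.

Suppose that $O\ne\Omega$. As $\Omega$ is connected, some disc contained in $O$ touches $\partial O$ at a point $x_1\in\Omega$. Let $\Pi$ be the half-plane which contains this disc and is tangent to it at $x_1$. The measure of $(\Pi\cap B(x_1,3r))\setminus O$ is at most $Cr^3$. So $\mathcal T\times O$ is thick at $(x_1,r)$ for all small $r$. It is admissible by Lemma 5.2.

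Lemma 5.1 then shows that $x_1\in O$, a contradiction. Hence $O=\Omega$ and $\mathcal K=H$. ∎

## 6. Local null controllability

We prove Proposition 1.8. Let $P_\Lambda$ be the spectral projector of $A$ on $[0,\Lambda]$. We use the following inequality of Chaves-Silva, Souza and Zhang [5], which extends that of Chaves-Silva and Lebeau [4] to measurable sets.

*If $B(x_0,4r_0)\subset\Omega$ and $E\subset B(x_0,r_0)$ has measure at least $m>0$, then*
$$\|\phi\|\le Ce^{C\sqrt\Lambda}\,\|\phi\|_{L^2(E)}\qquad\text{for all }\Lambda>0,\ \phi\in P_\Lambda H, \tag{6.1}$$
*where $C$ depends only on $\Omega$, the ball and $m$.*

For $t\in\mathcal T$, let $E_t$ now denote the part of the slice of $\mathcal E$ which lies in $B(x_0,r_0)$. By thickness, $|E_t|\ge r_0^2$. By (6.1), the operator $\mathcal G_t=P_\Lambda P\mathbf 1_{E_t}$ is invertible on $P_\Lambda H$, and its inverse has norm at most $Ce^{C\sqrt\Lambda}$.

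Put
$$\Lambda_n=2^n,\qquad t_n=t_*-\Lambda_n^{-1/8},\qquad\delta_n=\exp(-\Lambda_n^{3/4}).$$
Let $\mathcal T_n$ be the part of $\mathcal T$ in the first half of $(t_n,t_{n+1})$. Since $t_*$ is a density point of $\mathcal T$, we have $|\mathcal T_n|\ge c\Lambda_n^{-1/8}$ for $n$ large, with $c>0$.

Assume that $\|u(t_n)\|\le\delta_n$. On $(t_n,t_{n+1})$, with $\Lambda=\Lambda_n$, we use the force
$$f(t)=-\frac{\mathbf 1_{\mathcal T_n}(t)}{|\mathcal T_n|}\,\mathbf 1_{E_t}\,\mathcal G_t^{-1}e^{-(t-t_n)A}P_\Lambda u(t_n).$$
It is supported in $\mathcal E$. Since $D(A)\subset L^\infty$, it satisfies $\|f\|_\infty\le Ce^{C\sqrt{\Lambda_n}}\delta_n$.

Let $\tilde u$ solve the Stokes system with this force and with $\tilde u(t_n)=u(t_n)$. By construction, $P_\Lambda\tilde u$ vanishes at the midpoint of the interval. No force acts afterwards, so
$$\|\tilde u(t_{n+1})\|\le Ce^{C\sqrt{\Lambda_n}-c\Lambda_n^{7/8}}\,\delta_n .$$
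The energy inequality bounds $u$ in $C(H)\cap L^2(V)$ by $Ce^{C\sqrt{\Lambda_n}}\delta_n$. By (F1), $\|u(t_{n+1})-\tilde u(t_{n+1})\|\le C\|u\|_4^2$. Therefore
$$\|u(t_{n+1})\|\le Ce^{C\sqrt{\Lambda_n}}\big(e^{-c\Lambda_n^{7/8}}\delta_n+\delta_n^2\big).$$
As $2^{3/4}<2$, this is at most $\delta_{n+1}=\delta_n^{2^{3/4}}$ for all $n\ge n_0$, where $n_0$ is large.

We can thus start at any $t_n$ with $n\ge n_0$, from any state of norm at most $\delta_n$, and iterate. The resulting force is bounded. The Leray solution is continuous in $H$, so $u(t_*)=\lim u(t_n)=0$. This proves Proposition 1.8 and completes the proof of Theorem 1. ∎

## References

1. A. Agrachev, A. Sarychev, Navier–Stokes equations: controllability by means of low modes forcing, *J. Math. Fluid Mech.* 7 (2005).
2. J. Apraiz, L. Escauriaza, G. Wang, C. Zhang, Observability inequalities and measurable sets, *J. Eur. Math. Soc.* 16 (2014).
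3. C. Bardos, L. Tartar, Sur l'unicité rétrograde des équations paraboliques et quelques questions voisines, *Arch. Rational Mech. Anal.* 50 (1973).
4. F. W. Chaves-Silva, G. Lebeau, Spectral inequality and optimal cost of controllability for the Stokes system, *ESAIM Control Optim. Calc. Var.* 22 (2016).
5. F. W. Chaves-Silva, D. A. Souza, C. Zhang, Observability inequalities on measurable sets for the Stokes system and applications, *SIAM J. Control Optim.* 58 (2020).
6. P. Constantin, W. E, E. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, *Comm. Math. Phys.* 165 (1994).
7. J.-M. Coron, On the controllability of 2-D incompressible perfect fluids, *J. Math. Pures Appl.* 75 (1996).
8. J.-M. Coron, F. Marbach, F. Sueur, Small-time global exact controllability of the Navier–Stokes equation with Navier slip-with-friction boundary conditions, *J. Eur. Math. Soc.* 22 (2020).
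9. J.-M. Coron, F. Marbach, F. Sueur, P. Zhang, Controllability of the Navier–Stokes equation in a rectangle with a little help of a distributed phantom force, *Ann. PDE* 5 (2019); arXiv:1801.01860.
10. M. Costabel, A. McIntosh, On Bogovskiĭ and regularized Poincaré integral operators for de Rham complexes on Lipschitz domains, *Math. Z.* 265 (2010).
11. H. Fujita, H. Morimoto, On fractional powers of the Stokes operator, *Proc. Japan Acad.* 46 (1970).
12. Y. Giga, H. Sohr, Abstract $L^p$ estimates for the Cauchy problem with applications to the Navier–Stokes equations in exterior domains, *J. Funct. Anal.* 102 (1991).
13. S. Guerrero, O. Imanuvilov, J.-P. Puel, Remarks on global approximate controllability for the 2-D Navier–Stokes system with Dirichlet boundary conditions, *C. R. Math. Acad. Sci. Paris* 343 (2006).
14. F. Huang, Z. Liu, Y. Zhuo, Global controllability of the Navier–Stokes equations with no-slip walls, arXiv:2612.21185.
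15. F. Huang, Z. Liu, P. Zhang, Y. Zhuo, Global controllability of the Navier–Stokes equations with a scalar control, arXiv:2612.48905.
16. G. Lebeau, L. Robbiano, Contrôle exact de l'équation de la chaleur, *Comm. Partial Differential Equations* 20 (1995).
17. J. Liao, Q. Lü, Y. Wang, P. Zhang, Small time global controllability of Navier–Stokes equations, arXiv:2612.24492.
18. J.-L. Lions, Exact controllability for distributed systems. Some trends and some problems, in *Applied and Industrial Mathematics (Venice, 1989)*, Kluwer, 1991.
19. Y. Liu, T. Takahashi, M. Tucsnak, Single input controllability of a simplified fluid-structure interaction model, *ESAIM Control Optim. Calc. Var.* 19 (2013).
20. K. D. Phung, G. Wang, An observability estimate for parabolic equations from a measurable set in time and its applications, *J. Eur. Math. Soc.* 15 (2013).
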